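\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\LIM}{LIM}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\ww}{\mathsf{w}}
\newcommand{\rr}{\mathsf{r}}
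\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Absolutely continuous spectrum of substitutions]{Finite correlation relations and the absolutely continuous spectrum of substitution dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Lyapunov exponent condition of Bufetov, Solomyak and Yaari is necessary as well as sufficient for purely singular spectrum. This holds for the $\Z$-action of every primitive aperiodic substitution, and for its $\R$-actions with arbitrary tile lengths. We also show that an absolutely continuous component forces the substitution matrix to have an eigenvalue of modulus $\sqrt\theta$, in addition to the Perron--Frobenius eigenvalue $\theta$ and its conjugates. In particular, every primitive substitution with an irreducible characteristic polynomial has purely singular spectrum. So does every one on two or three letters, and singularity of the $\Z$-action is decidable.
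\end{abstract}

\maketitle

\section{Introduction}
The Rudin--Shapiro substitution and its relatives \cite{Q,F} have a Lebesgue spectral component, and it is natural to ask which other substitutions do. For substitutions of constant length one can use the theory of Queff\'elec \cite{Q} and the algorithm of Bartlett \cite{Ba}. In that case Berlinkov and Solomyak \cite{BeS} showed that an absolutely continuous component requires the substitution matrix to have an eigenvalue of modulus $\sqrt\theta$, where $\theta$ is its Perron--Frobenius eigenvalue. For non-constant length, the main tool has been a Lyapunov exponent $\chi\le\frac12\log\theta$. Strict inequality gives singular diffraction in the work of Baake et al.\ \cite{BFGR,BGM}, and singular dynamical spectrum in the work of Bufetov and Solomyak \cite{BS1,BS2}.

The main theorem of \cite{BS2} concerns $\Z$-actions for which the characteristic polynomial is irreducible. Yaari \cite[Theorem 4.5]{Y} extended it to reducible polynomials, under non-degeneracy assumptions, and to a class of $\R$-actions, by computing $\chi$ on the torus of a \emph{minimal subspace}. These results give one implication only, and the question of the converse was raised in \cite{BS2}. They also leave the inequality to be checked for each substitution. Rajabzadeh and Safaee \cite{RS} and Solomyak \cite{S} did so for large classes of substitutions on two letters, but whether a two-letter substitution can have a Lebesgue component is stated as an open question in \cite{S}.

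We answer both questions. In Section \ref{sec:white} we magnify a spectral measure at a point of positive density, and obtain in the limit a local observable whose spectral measure is exactly Lebesgue measure. In Section \ref{sec:minimal} we adapt the minimal subspace to arbitrary tile lengths, and turn such observables into a finite linear relation between letter correlations. Section \ref{sec:main} contains the two main results. By Theorem \ref{thm:criterion}, the spectrum is purely singular \emph{if and only if} $\chi<\frac12\log\theta$, for every primitive aperiodic substitution and all tile lengths. Theorem \ref{thm:eigenvalue} extends the theorem of Berlinkov and Solomyak to the same generality, and places the eigenvalue outside the minimal subspace. It follows that the inequality assumed in the main theorem of \cite{BS2} always holds. We also deduce an algorithm that decides singularity. In Section \ref{sec:three} we prove that an absolutely continuous component needs at least four letters, which is sharp, and Section \ref{sec:examples} contains examples.

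\section{Correlations and white vectors}\label{sec:white}
Throughout, $\zeta$ is a primitive aperiodic substitution on $d\ge2$ letters, and $(X,\mu)$ is its uniquely ergodic two-sided subshift, the \emph{$\Z$-action}; see \cite{Q}. A word is \emph{legal} if it occurs in $X$, and $\ell(\ww)\in\Z^d$ counts the letters of a word $\ww$. The substitution matrix $S$ satisfies $\ell(\zeta(\ww))=S\ell(\ww)$. Put $A=S^t$. Let $\rho$ be the vector of letter frequencies, so that $S\rho=\theta\rho$, and let $u>0$ satisfy $Au=\theta u$ and $\ip\rho u=1$. The pairing $\ip\cdot\cdot$ is bilinear, matrices carry the Frobenius norm, $e(t)=\exp(2\pi it)$, and $\hat f(\omega)=\int f(t)e(-\omega t)\,dt$.

A legal word $\ww$ is a concatenation of words $\zeta^n(a)$ with $\theta^n=O(|\ww|)$, boundedly many for each $n$. Hence, for $w\in\C^d$ and $\gamma\ne0$,
\begin{equation}\label{eq:sums}
\|A^nw\|=O(\theta^{\gamma n})\quad\Longrightarrow\quad \ip{\ell(\ww)}{w}=O(1+|\ww|^\gamma)\ \text{ for legal }\ww.
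\end{equation}
For a positive $v\in\R^d$, the \emph{$\R$-action associated with $v$} is the suspension flow $\varphi_t$ on $Y_v=\{(x,s):x\in X,\ 0\le s<v_{x_0}\}$, with the measure $\nu=\mu\times ds$. For $v=u$ it is called \emph{self-similar}. An action \emph{has a Lebesgue component} if Lebesgue measure is absolutely continuous with respect to its maximal spectral type.

For $\ww=\ww_1\cdots\ww_n$, let $R_\ww(\xi)$, $\xi\in\T^d$, be the row vector with entries
\[ R_\ww(\xi)_a=\sum_{j:\,\ww_j=a}e(-\ip{\ell(\ww_1\cdots\ww_{j-1})}{\xi}). \]
The \emph{spectral cocycle} of \cite{BS1} is the matrix $\M_n(\xi)$ whose $b$-th row is $R_{\zeta^n(b)}(\xi)$. With $\M=\M_1$ we have $R_{\zeta(\ww)}(\xi)=R_\ww(A\xi)\M(\xi)$. Thus $\M_n(\xi)=\M(A^{n-1}\xi)\cdots\M(\xi)$ and $\M_n(0)=A^n$.

For $x\in X$ put $\ell_j(x)=\ell(x_0\cdots x_{j-1})$ if $j\ge0$, and $\ell_j(x)=-\ell(x_j\cdots x_{-1})$ if $j<0$. The \emph{correlation matrices} $c(k)$, $k\in\Z^d$, and their formal Fourier series are
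\[ c_{ab}(k)=\sum_{j\in\Z}\mu\{x:x_0=a,\ x_j=b,\ \ell_j(x)=k\},\qquad \Sigma(\xi)=\sum_kc(k)e(-\ip k\xi). \]
Note that $c(-k)=c(k)^t$, and that for $v>0$ the support of $c$ meets each strip $|\ip kv|\le L$ in a finite set. By unique ergodicity, $|\ww|^{-1}R_\ww^*R_\ww\to\Sigma$ coefficientwise as the length of the legal word $\ww$ tends to infinity. This gives the renormalization equation (compare \cite{Q,BGM})
\begin{equation}\label{eq:renorm}
\Sigma(\xi)=\theta^{-n}\M_n(\xi)^*\,\Sigma(A^n\xi)\,\M_n(\xi).
\end{equation}

We will restrict such series to lines. A matrix measure is called \emph{positive} if its values are positive semidefinite. A measure $\sigma$ on $\R$ \emph{has density $h$ at $0$} if the total variation of $\sigma-h\,d\omega$ on $[-r,r]$ is $o(r)$ as $r\to0$.

\begin{lemma}\label{lem:lines}
Let $N$ be a positive matrix measure on a subtorus of $\T^d$ with Haar measure $m$, and let $\sum_kn(k)e(-\ip k\xi)$ be its Fourier series. Let $v$ be tangent to the subtorus, and suppose that $\sum_{|\ip kv-t|\le1}\|n(k)\|\le C$ for all $t\in\R$.
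\begin{enumerate}[font=\normalfont,label=(\alph*)]
\item For every $\xi$ in the subtorus, $\sum_kn(k)e(-\ip k{\xi+\omega v})$ defines a positive measure $N_{\xi,v}$ in the variable $\omega\in\R$. It gives mass $O(C)$ to unit intervals and is vaguely continuous in $\xi$.
\item If $H\,dm$ is the absolutely continuous part of $N$, then $N_{\xi,v}$ has density $H(\xi)$ at $0$ for $m$-a.e.\ $\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The series converges as a tempered distribution, uniformly in $\xi$. The Fej\'er means of $N$ are positive semidefinite polynomials, and their restrictions to the line converge to this distribution. So it is a positive measure. Testing against Schwartz functions gives the other claims.

(b) The map $(\xi,\omega)\mapsto(\xi+\omega v,\omega)$ carries $dN_{\xi,v}(\omega)\,dm(\xi)$ to $N\times d\omega$, as one sees by integrating a character times a Schwartz function. It also preserves $m\times d\omega$. Hence, for a.e.\ $\xi$, the absolutely continuous part of $N_{\xi,v}$ is $H(\xi+\omega v)\,d\omega$. Since $N_{\xi+\omega v,v}$ is a translate of $N_{\xi,v}$, the claim follows from Lebesgue's differentiation theorem and Fubini's theorem.
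\end{proof}

The lemma applies to $\Sigma$ for every $v>0$, and by dominated convergence $\Sigma_{\xi,v}$ is jointly vaguely continuous in $(\xi,v)$. If $g=(g_a)$ is a vector of compactly supported functions in $L^2(\R)$, then
\begin{equation}\label{eq:plancherel}
\int_{Y_v}\Big|\sum_je(-\ip{\ell_j(x)}\xi)\,g_{x_j}\big(s-\ip{\ell_j(x)}v\big)\Big|^2d\nu(x,s)=\int_\R\hat g^*\,d\Sigma_{\xi,v}\,\hat g.
\end{equation}
Indeed, for smooth $g$ both sides equal $\sum_{a,b,k}c_{ab}(k)e(-\ip k\xi)\int\overline{g_a(s)}g_b(s-\ip kv)\,ds$, by the invariance of $\mu$. The general case follows by mollifying.

\begin{lemma}\label{lem:type}
The $\R$-actions associated with $v$ and $A^nv$ are isomorphic. If $\Sigma_{0,A^nv}$ is singular for every $n\ge0$, they have purely singular spectrum. If $d\omega\ll\tr\Sigma_{0,v}$, they have a Lebesgue component.
\end{lemma}
\begin{proof}
By recognizability \cite{M}, $(x,s)\mapsto\varphi_s(\zeta^n(x),0)$ is an isomorphism $Y_{A^nv}\to Y_v$, up to normalization of the measures. The functions $g_{x_0}(s)$ on $Y_{A^nv}$ become the functions of the type of the level-$n$ supertile at the origin and the position in it. As $n$ varies these are dense in $L^2(Y_v)$, because a fixed neighbourhood of the origin lies in one supertile with probability tending to $1$. By polarizing \eqref{eq:plancherel}, their spectral measures are multiples of $\hat g^*\Sigma_{0,A^nv}\hat g$. Both claims follow, since a non-zero $\hat g_a$ has isolated zeros.
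\end{proof}

\begin{definition}
Let $\PP_v$ be the space of vector functions $\Phi=(\hat f_a)_a$ with
\[ f_a=\alpha_a\delta_0+\beta_a\delta_{v_a}+h_a',\qquad \alpha_a,\beta_a\in\C,\quad h_a\in L^2[0,v_a],\quad\int h_a=0. \]
Here $h_a$ is extended by zero and differentiated as a distribution. Put $\|\Phi\|^2=\sum_a(|\alpha_a|^2+|\beta_a|^2+\|h_a\|_2^2)$. We call $\Phi\in\PP_u$ a \emph{white vector at $\xi$} if $\Phi^*\Sigma_{\xi,u}\Phi=d\omega$. The set of $\xi\in\T^d$ at which there is a white vector is denoted by $W$.
\end{definition}

Every finite measure on $[0,v_a]$ has the form $f_a$. The next lemma supplies the compactness that we need.

\begin{lemma}\label{lem:normal}
Let $v$ range over a compact set of positive vectors. There is $C$ such that, for every $\xi$, each $\Phi\in\PP_v$ is a sum $\Phi'+\Phi''$ in $\PP_v$ with
\[ \|\Phi'\|^2\le C\int\frac{\Phi^*\,d\Sigma_{\xi,v}\,\Phi}{1+\omega^2},\qquad \Sigma_{\xi,v}\Phi''=0. \]
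If $\xi=0$, then in addition the sequence $(A^n\Phi''(0))_{n\ge0}$ is bounded.
\end{lemma}
\begin{proof}
Denote the integral by $I$. Let $B_x$ be a primitive of the distribution
\[ F_x=\sum_je(-\ip{\ell_j(x)}\xi)\,f_{x_j}(\,\cdot-\ip{\ell_j(x)}v). \]
Applying \eqref{eq:plancherel} to $g_a=1_{[-t,0]}*f_a$ gives $\int_{Y_v}|B_x(s+t)-B_x(s)|^2d\nu\le CI$ for $0\le t\le2\max_av_a$. Integrate this over $t$. If $x_0x_1=ab$, then up to a common constant
\[ B_x(s)=h_a(s)\ \text{ on }(0,v_a),\qquad B_x(v_a+s)=\beta_a+e(-\xi_a)(\alpha_b+h_b(s))\ \text{ on }(0,v_b). \]
Pairs of points in the first tile give $\|h_a\|_2^2\le CI$, since $h_a$ has mean zero. Pairs with one point in each tile then give $|e(\xi_a)\beta_a+\alpha_b|^2\le CI$ for every legal word $ab$.

In the coordinates $\alpha_a$ and $e(\xi_a)\beta_a$, these linear forms do not depend on $\xi$ or $v$. Let $(\alpha'',\beta'')$ be the orthogonal projection of $(\alpha,\beta)$ to their common kernel, and let $\Phi''$ have the data $(\alpha'',\beta'',0)$. Then $\Phi'=\Phi-\Phi''$ satisfies the bound. The distribution $F_x$ built from $\Phi''$ is zero, so \eqref{eq:plancherel} gives $\Phi''^*\Sigma_{\xi,v}\Phi''=0$, and $\Sigma_{\xi,v}\Phi''=0$ by positivity. If $\xi=0$, the sum $\ip{\ell(\ww)}{\alpha''+\beta''}$ telescopes to two terms for every legal $\ww$. Taking $\ww=\zeta^n(b)$ proves the last claim.
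\end{proof}

\begin{proposition}\label{prop:zoom}
The set $W$ is closed. If $v>0$ and some diagonal entry of $\Sigma_{\xi,v}$ has positive density at $0$, then every limit point of $(A^n\xi)_{n\ge0}$ in $\T^d$ belongs to $W$.
\end{proposition}
\begin{proof}
Suppose that $\xi_n\to\eta$, $v_n\to u$ and $\Phi_n\in\PP_{v_n}$. Suppose also that $\sigma_n=\Phi_n^*\Sigma_{\xi_n,v_n}\Phi_n$ tends vaguely to $d\omega$, with $\int(1+\omega^2)^{-1}d\sigma_n$ bounded. Replacing $\Phi_n$ by $\Phi_n'$ does not change $\sigma_n$, and makes the norms bounded. By weak compactness in $L^2$, a subsequence converges locally uniformly to some $\Phi\in\PP_u$, and $\Phi$ is white at $\eta$. In particular, $W$ is closed.

For the second claim, scale $v$ so that $\ip\rho v=1$. Then $v_n=\theta^{-n}A^nv\to u$. For $w\in\C^d$ put $\sigma=w^*\Sigma_{\xi,v}w$ and $\Phi_n(\omega)=\theta^{-n/2}\M_n(\xi+\theta^{-n}\omega v)w$. The $b$-th entry of $\Phi_n$ is the transform of a finite measure on $[0,(v_n)_b]$, so $\Phi_n\in\PP_{v_n}$. By \eqref{eq:renorm},
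\begin{equation}\label{eq:zoom}
\big(\Phi_n^*\,\Sigma_{A^n\xi,v_n}\Phi_n\big)(E)=\theta^n\sigma(\theta^{-n}E)\qquad\text{for Borel }E\subset\R.
\end{equation}
Take for $w$ a multiple of a coordinate vector such that $\sigma$ has density $1$ at $0$. Then $\sigma([-r,r])\le Cr$ for all $r>0$. The measures \eqref{eq:zoom} obey the same bound and tend to $d\omega$, so the first paragraph applies.
\end{proof}

\section{The minimal subspace and finite relations}\label{sec:minimal}
Replacing $\zeta$ by a power changes none of the actions. From now on we do so, and assume that \emph{no ratio of two distinct non-zero eigenvalues of $A$ is a root of unity}. Given $v>0$, write $v=v_++v_-$, where $v_+$ and $v_-$ lie in the sums of the generalized eigenspaces of $A$ with $|\lambda|\ge1$ and $|\lambda|<1$, respectively.

\begin{definition}
Let $V$ be the smallest $A$-invariant subspace of $\R^d$ that is spanned by rational vectors and contains $v_+$. Let $m$ be the normalized Haar measure of $\T_V=V/(V\cap\Z^d)$, and put
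\[ \chi_{\zeta,v}=\inf_{n\ge1}\frac1n\int_{\T_V}\log\|\M_n(\xi)\|\,dm(\xi). \]
\end{definition}

Thus $V$ is Yaari's minimal subspace of $v_+$. It contains $u$, the limiting direction of $A^nv_+$. It lies in $A^d\R^d$, so $A|_V$ is invertible and preserves $m$. Also, $V$ does not change if $v$ is replaced by $A^nv$.

\begin{example}\label{ex:V}
(a) Let $p_\theta$ be the minimal polynomial of $\theta$ and let $U=\ker p_\theta(A)$. The characteristic polynomial of $A|_U$ is $p_\theta$, and $V=U$ for all positive $v\in U$; see \cite[Example 3.3(c)]{Y}. The smallest rational subspace containing $u$ is automatically invariant, so it equals $U$. Hence $U$ is the same for all powers of $\zeta$, and $U\subset V$ for every $v$.

(b) If $v$ is rational, then $V=V':=A^d\Span\{v,Av,\dots,A^{d-1}v\}$. Indeed, $V\subset V'$, and $A$ acts on $V'/V$ with a non-zero integer determinant and with all eigenvalues inside the unit circle. This forces $V'=V$.

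A non-singular matrix satisfying our assumption is a rational polynomial in each of its powers. So under the hypotheses of \cite[Theorem 4.5]{Y} we recover the subspace and the exponent used there. Passing to $\zeta^j$ multiplies both $\chi_{\zeta,v}$ and $\log\theta$ by $j$.
\end{example}

The orbit of $\omega v$ need not be uniformly distributed in $\T_V$. The following weaker property always holds, and it is enough for us.

\begin{lemma}\label{lem:dense}
If $g\ne0$ is a trigonometric polynomial on $\T_V$, then the set of $\omega\in\R$ with $g(\omega A^nv_+)\to0$ has measure zero.
\end{lemma}
\begin{proof}
Let $k$ be the difference of two distinct frequencies of $g$. By the minimality of $V$, the linear recurrence sequence $\ip k{A^nv_+}$ is not identically zero. Its roots have modulus at least $1$. So it equals $n^jr^n(P_k(n)+o(1))$, where $j\ge0$, $r\ge1$, and $P_k(n)$ is a non-zero linear combination of powers $\lambda^n$ with $|\lambda|=1$. No ratio of two of these $\lambda$ is a root of unity, so $P_k$ has finitely many zeros by the Skolem--Mahler--Lech theorem \cite{EPSW}. The product of the finitely many $P_k$ is then a non-zero almost periodic sequence, and does not tend to $0$. Since each $P_k$ is bounded, there is a subsequence along which every $\ip k{A^nv_+}$ has a non-zero limit in $[-\infty,\infty]$.

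Group two frequencies of $g$ together if the limit for their difference is finite. Let $Z\subset\R$ be bounded and of positive measure. By the Riemann--Lebesgue lemma, along the subsequence $\int_Z|g(\omega A^nv_+)|^2d\omega$ tends to a sum of integrals $\int_Z|g_i|^2$, one for each group, where each $g_i$ is a non-zero exponential sum. This limit is positive, so $g(\omega A^nv_+)$ cannot tend to zero throughout $Z$.
\end{proof}

Let $\Lambda=\Z^d/(\Z^d\cap V^\perp)$ be the dual group of $\T_V$. Fix a norm on $\Lambda\otimes\R$, and put $\Lambda(L)=\{k\in\Lambda:|\ip ku|\le L\}$. The matrix $S$ acts injectively on $\Lambda$. Summing over cosets, we regard $c$ as a function on $\Lambda$; its support meets each $\Lambda(L)$ in a finite set. Then $\Sigma$ becomes the Fourier series of a positive measure $\Sigma_V$ on $\T_V$, the weak limit of $|\ww|^{-1}R_\ww^*R_\ww\,dm$, and \eqref{eq:renorm} still holds. For $\Gamma:\Lambda\to M_d(\C)$ supported in some $\Lambda(L)$, define
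\[ (\Gamma\star c)(k)=\sum_{a,b}\sum_{h\in\Lambda}\Gamma_{ab}(h)\,c_{ab}(k-h). \]

\begin{definition}
A \emph{finite relation on $V$} is a finitely supported $\Gamma$ such that $\Gamma\star c$ is finitely supported and not identically zero. Equivalently, it is an identity
\begin{equation}\label{eq:relation}
\tr(G\,\Sigma_V)=g\,dm,
\end{equation}
where $G$ and $g\ne0$ are matrix and scalar trigonometric polynomials on $\T_V$.
\end{definition}

\begin{proposition}\label{prop:relation}
If no non-zero trigonometric polynomial on $\T_V$ vanishes on $W\cap\T_V$, then there is a finite relation on $V$.
\end{proposition}

We first show that a relation which holds far enough holds everywhere. Fix $L>0$. For $\Gamma$ with finite support in $\Lambda(L)$, put
\[ \tau(\Gamma)=\inf\{\ip ku:\ip ku>L,\ (\Gamma\star c)(k)\ne0\}\in(L,\infty]. \]

\begin{lemma}\label{lem:gap}
Let $D=d^2+1$. The function $\tau$ cannot take $D+1$ finite values that are pairwise more than $2DL$ apart. In particular, its finite values are bounded. The same holds with $-u$ in place of $u$.
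\end{lemma}
\begin{proof}
Consider the convolution ring of functions on $\Lambda$ whose support meets each half-space $\ip ku\le t$ in a finite set. The \emph{order} of a non-zero element is the minimum of $\ip ku$ on its support. Orders add under convolution, because the group ring $\C[\Lambda]$ is a domain.

Suppose that $\Gamma_0,\dots,\Gamma_D$ give values as in the statement. Let $c^+$ be the restriction of $c$ to $\ip ku>0$, and let $F_i$ be the restriction of $\Gamma_i\star c$ to $\ip ku>L$. Then $F_i$ has order $\tau(\Gamma_i)$, and $F_i=\Gamma_i\star c^+-g_i$ with $g_i$ finitely supported in $\Lambda(L)$. The $D+1$ vectors $(\Gamma_i,g_i)\in\C[\Lambda]^D$ are linearly dependent. By Cramer's rule we can take the coefficients $E_i$ of a non-trivial dependence to be zero or, up to sign, minors of size at most $D$. These are supported in $\Lambda(DL)$. Now $\sum_iE_i*F_i=0$, although the non-zero terms of this sum have distinct orders. This is impossible.
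\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:relation}]
Put $L=1+\max_au_a$ and $\Lambda^\circ=\{k\in\Lambda:|\ip ku|<1\}$. Let $\Phi$ be white at $\xi\in W\cap\T_V$, and let $\psi\in C_c^\infty(-1,1)$. Define smooth functions $\gamma_{ab}$, supported in $[-L,L]$, by $\hat\gamma_{ab}=\overline{\Phi_a}\Phi_b\hat\psi$. Integrating $e(\omega t)\hat\psi(\omega)$ against $\Phi^*\Sigma_{\xi,u}\Phi=d\omega$ gives
\[ \sum_{a,b,k}c_{ab}(k)\,e(-\ip k\xi)\,\gamma_{ab}(t-\ip ku)=\psi(t). \]
So $\Gamma_{ab}(k)=e(\ip k\xi)\gamma_{ab}(\ip ku)$ satisfies $(\Gamma\star c)(k)=e(\ip k\xi)\psi(\ip ku)$.

Let $\mathcal E$ be the linear span of all these $\Gamma$. Each $\Gamma\in\mathcal E$ is supported in $\Lambda(L)$, and $\Gamma\star c$ is supported in $\Lambda^\circ$. For a finite set $P\subset\Lambda^\circ$, the map $\Gamma\mapsto(\Gamma\star c)|_P$ sends $\mathcal E$ onto $\C^P$. Otherwise, taking $\psi=1$ on $\ip Pu$, we would find a non-zero polynomial with frequencies in $P$ that vanishes on $W\cap\T_V$.

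It remains to make the support finite. By Lemma \ref{lem:gap}, choose $T>L$ larger than all finite values of $\tau$, for both $u$ and $-u$. Choose $R>0$ such that $\|k\|\le R$ whenever $k\in\Lambda(T+L)$ and $c(k)\neq0$. Let $a(N)$ and $b(N)$ count the points of norm at most $N$ in $\Lambda^\circ$ and $\Lambda(L)$. Finitely many translates of $\Lambda^\circ$ cover $\Lambda(L)$, so $b(N)\le Ca(N+C)$. There is an $N$ with
\[ b(N+2R)-b(N)<a(N). \]
For otherwise $b(N+2R)\ge(1+1/C)\,b(N-C)$ for all $N\ge C$, whereas $b$ grows at most polynomially.

By counting dimensions, some $\Gamma\in\mathcal E$ vanishes for $N<\|k\|\le N+2R$ and has $(\Gamma\star c)(k_0)\ne0$ at a point $k_0\in\Lambda^\circ$ with $\|k_0\|\le N$. Let $\Gamma'$ be its restriction to $\|k\|\le N$. For $k\in\Lambda(T)$, the value $(\Gamma'\star c)(k)$ equals $(\Gamma\star c)(k)$ if $\|k\|\le N+R$, and is zero otherwise. Hence $\Gamma'\star c$ is non-zero at $k_0$ and vanishes for $1\le|\ip ku|\le T$. By the choice of $T$ it vanishes outside $\Lambda(L)$, so its support is finite.
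\end{proof}

\begin{remark}
The comparison of volume with boundary is the one used to find finitely supported eigenfunctions of operators on Delone sets \cite{KLS}. Lemma \ref{lem:gap} is an elementary relative of the zero estimates in Mahler's method \cite{N}.
\end{remark}

\section{Applications to the spectrum}\label{sec:main}
Our first main result characterizes singularity.

\begin{theorem}\label{thm:criterion}
Let $\zeta$ be a primitive aperiodic substitution, replaced by a power as in Section \ref{sec:minimal}, and let $v\in\R^d$ be positive. Then $\chi_{\zeta,v}\le\frac12\log\theta$, and the following are equivalent.
\begin{enumerate}[font=\normalfont,label=(\alph*)]
\item The spectrum of the $\R$-action associated with $v$ is not purely singular.
\item This action has a Lebesgue component.
\item $\chi_{\zeta,v}=\frac12\log\theta$.
\item There is a finite relation on $V$.
\end{enumerate}
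For $v=(1,\dots,1)^t$, the $\R$-action may be replaced by the $\Z$-action in {\normalfont(a)} and {\normalfont(b)}.
\end{theorem}
\begin{proof}
The inequality is proved as in \cite{BGM,BS2}. Since $u\in V$, distinct prefixes of a word have distinct images in $\Lambda$. So $\int\|\M_n\|^2dm=\sum_b|\zeta^n(b)|=O(\theta^n)$, and Jensen's inequality applies. The implication (b)$\Rightarrow$(a) is trivial.

(a)$\Rightarrow$(d). By Lemma \ref{lem:type}, after replacing $v$ by some $A^jv$ we may assume that a diagonal entry of $\Sigma_{0,v}$ is not singular. Then, for a set of $\omega$ of positive measure, that entry of $\Sigma_{\omega v,v}$ has positive density at $0$. For these $\omega$, all limit points of $\omega A^nv_+$ lie in $W\cap\T_V$, by Proposition \ref{prop:zoom} and because $A^nv_-\to0$. By Lemma \ref{lem:dense}, a trigonometric polynomial vanishing on $W\cap\T_V$ is zero. Now apply Proposition \ref{prop:relation}.

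(d)$\Rightarrow$(b). By Lemma \ref{lem:dense}, we can choose $n$ such that $v'=A^nv_+$ is positive and the analytic function $g(\omega v')$ is not identically zero. Restricting the Fourier series in \eqref{eq:relation} to the line $\R v'$ gives $\tr(G(\omega v')\Sigma_{0,v'})=g(\omega v')\,d\omega$. By Lemma \ref{lem:type}, the action associated with $v'$ has a Lebesgue component. The difference of the roof functions of $A^nv$ and $v'$ has bounded Birkhoff sums by \eqref{eq:sums}, so it is a coboundary by the Gottschalk--Hedlund theorem. Hence the actions associated with $v'$, $A^nv$ and $v$ are isomorphic (compare \cite{CS}).

For the next two implications, let $H\,dm$ be the absolutely continuous part of $\Sigma_V$.

(d)$\Rightarrow$(c). We have $|g|\le C\tr H$ a.e. Since $\log|g|$ and $\tr H$ are integrable, so is $\log\tr H$. By \eqref{eq:renorm}, $\tr H(\xi)\le\theta^{-n}\|\M_n(\xi)\|^2\tr H(A^n\xi)$ a.e. Taking logarithms and integrating, we get $\int\log\|\M_n\|\,dm\ge\frac n2\log\theta$.

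(c)$\Rightarrow$(d). Put $F_n=\theta^{-n/2}\|\M_n\|$. Then $\int F_n\,dm\ge1$ by Jensen's inequality, and $F_n^2\,dm$ converges weakly to a positive multiple $\sigma$ of $\tr\Sigma_V$. Suppose that $\sigma$ is singular. Given $\varepsilon>0$, there is a continuous $0\le f\le1$ with $\int f\,dm<\varepsilon$ and $\int(1-f)\,d\sigma<\varepsilon$. The Cauchy--Schwarz inequality, applied to $fF_n$ and to $(1-f)F_n$, gives $\limsup\int F_n\,dm\le C\sqrt\varepsilon$, a contradiction. (This is the usual $L^1$ test for Riesz products; compare \cite{Bo}.) So $H\ne0$ on a set of positive measure. Almost every point of $\T_V$ is a limit point of its own orbit. Hence $m(W\cap\T_V)>0$, by Lemma \ref{lem:lines}(b) and Proposition \ref{prop:zoom}, and Proposition \ref{prop:relation} applies.

Finally, for $v=(1,\dots,1)^t$ the map $\varphi_1$ is the product of the shift and an identity map. So the maximal spectral type of the $\Z$-action is the image modulo $1$ of that of the $\R$-action.
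\end{proof}

The second main result shows that these conditions can often be excluded by looking at the matrix alone.

\begin{theorem}\label{thm:eigenvalue}
If the conditions of Theorem \ref{thm:criterion} hold, then the map induced by $A$ on $\R^d/V$ has an eigenvalue of modulus $\sqrt\theta$. Moreover, $0\in W$, and the self-similar $\R$-action has a Lebesgue component.
\end{theorem}

For the proof we construct a second measure $\Sigma'$ with the same absolutely continuous part as $\Sigma_V$. Choose a letter $a_0$ and a non-empty word $\rr$ beginning with $a_0$ such that $\rr a_0$ is legal. Let $k_n\in\Lambda$ be the image of $\ell(\zeta^n(\rr))$, and put $t_n=\ip{k_n}u=\theta^nt_0$. Fix a Banach limit $\LIM$. By duality there is a measurable $\psi:\T_V\to[0,2]$ such that
\[ \int f\psi\,d\tr\Sigma_V=\LIM_n\int f(\xi)\big(1-\cos2\pi\ip{k_n}\xi\big)\,d\tr\Sigma_V(\xi),\qquad f\in L^1(\tr\Sigma_V). \]
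Put $\Sigma'=\psi\Sigma_V$. By the Riemann--Lebesgue lemma, $\Sigma'$ and $\Sigma_V$ have the same absolutely continuous part. The Fourier coefficients of $\Sigma'$ are
\[ c(k)-\tfrac12\kappa(k)-\tfrac12\kappa(-k)^t,\qquad\text{where }\kappa(k)=\LIM_nc(k+k_n). \]
Taking limits of finite sums, we see that $\kappa$ inherits from $c$ the summability condition of Lemma \ref{lem:lines} in the direction $u$. That lemma, applied to $\Sigma'$ and $2\Sigma_V-\Sigma'$, gives $0\le\Sigma'_{\xi,u}\le2\Sigma_{\xi,u}$ for all $\xi\in\T_V$. Since $k_{n+1}=Sk_n$ and $\LIM$ is shift-invariant, $\Sigma'$ also satisfies \eqref{eq:renorm}.

For a vector function $\Phi$ and $T\ge1$, put
\[ Q_T(\Phi)=\int\Big(\frac{\sin\pi T\omega}{\pi\omega}\Big)^2\Phi^*\,d\Sigma_{0,u}\,\Phi, \]
and define $Q_T'\le2Q_T$ in the same way from $\Sigma'_{0,u}$. Regard $y\in Y_u$ as a tiling of $\R$, and let $\ell(y,t)\in\Z^d$ count the tiles with left endpoint in $[0,t)$. For a constant vector $w$, \eqref{eq:plancherel} gives
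\begin{equation}\label{eq:variance}
Q_T(w)=\int|f_T|^2d\nu,\qquad f_T(y)=\ip{\ell(y,T)}w.
\end{equation}

\begin{lemma}\label{lem:loss}
Let $\delta=\mu[\rr a_0]\,u_{a_0}>0$. If $w\in V\otimes\C$ and $\|A^nw\|=O(\theta^{n/2})$, then
\[ Q_T(w)-Q_T'(w)\ge\delta\,Q_T(w)-o(T)\qquad\text{as }T\to\infty. \]
\end{lemma}
\begin{proof}
By \eqref{eq:sums}, $|f_T|\le C\sqrt T$. Define $\Delta_n(y)=\ell(y,t_n)-k_n$ as an element of $\Lambda$, and put $p(R)=\LIM_n\nu\{\|\Delta_n\|\le R\}$. The function $p$ is non-decreasing and bounded. Below, $C_T$ denotes constants that may depend on $T$, but not on $n$ or $R$. From the Fourier coefficients of $\Sigma'$,
\[ Q_T(w)-Q_T'(w)=\lim_{R\to\infty}\LIM_n\operatorname{Re}\sum_{\|k\|\le R}w^*c(k+k_n)w\,\big(T-|\ip ku|\big)_+. \]
Expand $\overline{f_T}\cdot(f_T\circ\varphi_{t_n})$ as a sum over pairs of tiles with left endpoints in $[0,T)$ and in $[t_n,t_n+T)$. The displayed sum is the integral of the part coming from the pairs whose displacement in $\Lambda$ is $k+k_n$ with $\|k\|\le R$. For every pair, $\|k-\Delta_n(y)\|\le C_T$. So replacing the condition $\|k\|\le R$ by $\|\Delta_n\|\le R$ changes the Banach limit by at most $C_T(p(R+C_T)-p(R-C_T))$, which tends to $0$ as $R\to\infty$. Therefore
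\begin{equation}\label{eq:loss}
Q_T(w)-Q_T'(w)=\lim_{R\to\infty}\LIM_n\operatorname{Re}\int_{\|\Delta_n\|\le R}\overline{f_T}\cdot(f_T\circ\varphi_{t_n})\,d\nu.
\end{equation}

Given $\varepsilon>0$, choose $R_0$ with $\sup p-p(R_0)<\varepsilon$; it does not depend on $T$. Since $w\in V\otimes\C$, pairing with $w$ is defined on $\Lambda$, and
\[ f_T\circ\varphi_{t_n}-f_T=\ip{\Delta_n\circ\varphi_T-\Delta_n}{w}. \]
If $\|\Delta_n\|\le R$, then $\|\Delta_n\circ\varphi_T\|\le R+C_T$. As $\varphi_T$ preserves $\nu$, both norms are at most $R_0$ on the domain of integration in \eqref{eq:loss}, apart from a set whose measure has Banach limit below $2\varepsilon$. It follows that
\[ Q_T(w)-Q_T'(w)\ge\LIM_n\int_{\Delta_n=0}|f_T|^2d\nu-CR_0\sqrt T-C\varepsilon T. \]

By unique ergodicity, the last integral can be computed as an average along the tiling given by $\zeta^n(x)$, for any $x\in X$. We have $\Delta_n=0$ whenever the origin lies in a block $\zeta^n(x_j)$ such that $\rr a_0$ occurs in $x$ at position $j$. These blocks cover a proportion $\delta$ of the line. The average of $|f_T|^2$ over such a block tends to $Q_T(w)$ as $n\to\infty$, uniformly in the block. So the Banach limit is at least $\delta Q_T(w)$, and the lemma follows because $\varepsilon$ is arbitrary.
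\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eigenvalue}]
By \eqref{eq:relation}, the common density $H$ of $\Sigma_V$ and $\Sigma'$ is non-zero a.e. Almost every $\xi\in\T_V$ is recurrent, and for almost every $\xi$ both $\Sigma_{\xi,u}$ and $\Sigma'_{\xi,u}$ have density $H(\xi)$ at $0$. The proof of Proposition \ref{prop:zoom}, with $v=u$, applies to the two measures at once: \eqref{eq:zoom} holds for both with the same $\Phi_n$, and the discarded vectors $\Phi_n''$ are null for both. So for a.e.\ $\xi\in\T_V$ there is $\Phi\in\PP_u$ with
\[ \Phi^*\Sigma_{\xi,u}\Phi=\Phi^*\Sigma'_{\xi,u}\Phi=d\omega. \]
By the first paragraph of that proof, the set of such $\xi$ is closed, so it contains $0$. In particular $0\in W$, and the self-similar action has a Lebesgue component by Lemma \ref{lem:type}.

Fix such a $\Phi$ for $\xi=0$, and put $w=\Phi(0)$. Then $Q_T(\Phi)=Q_T'(\Phi)=T$. We have $\Phi-w=O(|\omega|)$ near $0$, and $(\Phi-w)^*\Sigma_{0,u}(\Phi-w)\le2\,d\omega+2w^*\Sigma_{0,u}w$ has bounded mass on unit intervals. Hence $Q_T(\Phi-w)=O(1)$, and so
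\begin{equation}\label{eq:both}
Q_T(w)=T+o(T),\qquad Q'_T(w)=T+o(T).
\end{equation}
For the same reasons, $\sigma=w^*\Sigma_{0,u}w$ satisfies $\sigma([-r,r])\le Cr$ for all $r>0$. Apply \eqref{eq:zoom} and Lemma \ref{lem:normal} with $\xi=0$ and $v=u$. They show that $\Phi_n(0)=\theta^{-n/2}A^nw$ is the sum of a vector of norm $O(1)$ and a vector with a bounded $A$-orbit. The latter has no component in the generalized eigenspaces with $|\lambda|>1$. Thus $\|A^nw\|=O(\theta^{n/2})$.

We can therefore write $w=w_1+w_2$, where $w_1$ and $w_2$ belong to the sums of the generalized eigenspaces with $|\lambda|=\sqrt\theta$ and $|\lambda|<\sqrt\theta$, and $\|A^nw_1\|=O(\theta^{n/2})$. By \eqref{eq:sums} and \eqref{eq:variance}, $Q_T(w_2)=o(T)$, so \eqref{eq:both} holds for $w_1$. Lemma \ref{lem:loss} now shows that $w_1\notin V\otimes\C$. The image of $w_1$ in the quotient is thus non-zero, which gives the required eigenvalue.
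\end{proof}

\begin{corollary}\label{cor:irreducible}
Let $\zeta$ be any primitive aperiodic substitution.
\begin{enumerate}[font=\normalfont,label=(\alph*)]
\item If the polynomial $\det(xI-S)/p_\theta(x)$ has no root of modulus $\sqrt\theta$, then the $\Z$-action and all the $\R$-actions have purely singular spectrum. This holds whenever the characteristic polynomial of $S$ is irreducible over $\Q$.
\item For all positive $v$ outside a countable union of hyperplanes, the $\R$-action associated with $v$ has purely singular spectrum.
\end{enumerate}
\end{corollary}
\begin{proof}
(a) The polynomial is the characteristic polynomial of $A$ on $\R^d/U$. So the hypothesis passes to powers of $\zeta$, and $\R^d/V$ is a quotient of $\R^d/U$.

(b) Let $V'$ be a proper rational invariant subspace of $A^d\R^d$. On $A^d\R^d/V'$ the determinant of $A$ is a non-zero integer, so some eigenvalue has modulus at least $1$. Hence $\{v:v_+\in V'\}$ is a proper subspace of $\R^d$. Outside these countably many subspaces, $V=A^d\R^d$ and $A$ is nilpotent on $\R^d/V$.
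\end{proof}

\begin{corollary}
There is an algorithm which decides, given a primitive aperiodic substitution, whether its $\Z$-action has purely singular spectrum. The same holds for the self-similar $\R$-action and for the $\R$-actions with rational tile lengths.
\end{corollary}
\begin{proof}
A suitable power of $\zeta$ is computable, and so is $V$, by Example \ref{ex:V}. The spectrum is singular if and only if $\int\log(1/j+\|\M_n\|)\,dm<\frac n2\log\theta$ for some $j,n\ge1$. These integrals can be computed to any precision, so a search detects the singular case. We run in parallel a search for a finite relation.

Word frequencies are computable elements of $\Q(\theta)$ \cite{Q}, and hence so are the entries of $c(k)$. If a finite relation exists, applying a suitable $\Q(\theta)$-linear functional $\C\to\Q(\theta)$ gives one with entries in $\Q(\theta)$. It is therefore enough to compute, for large integers $L$, a bound $T_0(L)$ for the finite values in Lemma \ref{lem:gap}. We can then search for a pair $(\Gamma,L)$, with $\Gamma$ finitely supported in $\Lambda(L)$, such that $\Gamma\star c$ vanishes for $L<|\ip ku|\le T_0(L)$ but not on all of $\Lambda(L)$.

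Fix representatives $j$ of the finite group $\Lambda/S\Lambda$. Comparing coefficients in \eqref{eq:renorm} with $n=1$ gives $(\Gamma\star c)(Sk+j)=(\Gamma_j\star c)(k)$, where $\Gamma_j$ has finite support in $\Lambda((L+C_0)/\theta)$. Here $C_0$ is computable, and we take it to bound all $|\ip ju|$ as well. Let $(\theta-1)L\ge C_0$. If $\theta L+C_0<\tau(\Gamma)<\infty$ and the infimum is attained at $Sk+j$, then $\tau(\Gamma_j)=\ip ku$, so that $|\theta\tau(\Gamma_j)-\tau(\Gamma)|\le C_0$. Starting from a finite value above a computable threshold, $D$ such steps produce $D+1$ values that contradict Lemma \ref{lem:gap}. The same argument applies to $-u$.
\end{proof}

\begin{remark}
(a) Under the hypotheses of \cite[Theorem 4.5]{Y}, the implication (a)$\Rightarrow$(c) of Theorem \ref{thm:criterion} is that theorem. The proof there uses uniform distribution and the dimension estimates of \cite{BS1}, neither of which is needed here.

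(b) For the $\Z$-action of a substitution of constant length, the eigenvalue statement in Theorem \ref{thm:eigenvalue} is the theorem of \cite{BeS}. The idea of reading the eigenvalue from a spectral measure near $0$ comes from that paper. The times $t_n$ are of the kind used by Dekking and Keane \cite{DK} to exclude mixing.

(c) The eigenvalue condition is not sufficient for a Lebesgue component: $0\mapsto0001$, $1\mapsto1110$ has eigenvalues $4$ and $2$, and is singular by Theorem \ref{thm:three}. Our results do not separate discrete from singular continuous spectrum. For irreducible Pisot substitutions they give singularity, which is weaker than the Pisot conjecture.
\end{remark}

\section{Substitutions on two and three letters}\label{sec:three}
The Rudin--Shapiro substitution has four letters, so the next result is sharp.

\begin{theorem}\label{thm:three}
For a primitive aperiodic substitution on two or three letters, the $\Z$-action and all the $\R$-actions have purely singular spectrum.
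\end{theorem}

Let $\RR=\C[z,z^{-1}]$. The \emph{extreme coefficients} of a non-zero element of $\RR$ are those of its highest and lowest terms. Suppose that $r\in\RR$, that $q\ge2$ is an integer, that $\lambda>0$, and that $h\ne0$ is a rational function with $\lambda h(z)=|r(z)|^2h(z^q)$ on the unit circle. Extend this to an identity of rational functions and compare leading terms at infinity. We find that
\begin{equation}\label{eq:extreme}
\text{the product of the extreme coefficients of $r$ has modulus $\lambda$.}
\end{equation}

\begin{lemma}\label{lem:scalar}
If the coefficients of $r_n(z)=r(z)r(z^q)\cdots r(z^{q^{n-1}})$ are bounded uniformly in $n$, then no rational $h\ne0$ satisfies $qh(z)=|r(z)|^2h(z^q)$ on the unit circle.
\end{lemma}
\begin{proof}
The extreme coefficients of $r_n$ are the $n$-th powers of those of $r$. So the latter have modulus at most $1$, contrary to \eqref{eq:extreme}.
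\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
Suppose that one of the actions is not singular. By Theorem \ref{thm:eigenvalue}, $0\in W$ and $A$ has an eigenvalue of modulus $\sqrt\theta$ on $\R^d/U$. If $\theta$ were irrational, this quotient would have dimension $1$, so $\sqrt\theta$ would be an integer. Hence $\theta=q$ is an integer. Rescale $u$ to a primitive integer vector, and parametrize the circle $\T_U$ by $z=e(-\omega)$, $\xi=\omega u$. We write $\Sigma$ for $\Sigma_U$. The entries of $\M_n(z)$ are polynomials with coefficients $0$ and $1$.

\emph{Step 1: a quotient cocycle.} We use the invariant section $p(z)=(1-z^{u_a})_a$ of \cite{RS,S}. By telescoping, $R_\ww p=1-z^{\ip{\ell(\ww)}u}$. So $\M(z)p(z)=p(z^q)$ and $\Sigma p=0$. The entries of $p/(1-z)$ are coprime, so this vector is the first column of some $B\in GL_d(\RR)$. Then
\begin{equation}\label{eq:block}
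B(z^q)^{-1}\M(z)B(z)=\begin{pmatrix}1+z+\dots+z^{q-1}&*\\0&N(z)\end{pmatrix}.
\end{equation}
The product $N_n(z)=N(z^{q^{n-1}})\cdots N(z)$ is a block of $B(z^{q^n})^{-1}\M_n(z)B(z)$, so its coefficients are bounded uniformly in $n$. Away from $z=1$ we have $B^*\Sigma B=\operatorname{diag}(0,\tilde\Sigma)$, where $\tilde\Sigma$ denotes the lower right block. Where $z^q\ne1$, the measure $\tilde\Sigma$ and the density $\tilde H$ of its absolutely continuous part both solve
\begin{equation}\label{eq:P}
qP(z)=N(z)^*P(z^q)N(z).
\end{equation}

Let $\mathcal G$ consist of the $G\in M_{d-1}(\RR)$ that are Hermitian on the circle and for which $\tr(G\tilde\Sigma)$ equals $g_G\,dm$ plus finitely many atoms, for some $g_G\in\RR$. This is a module over the real trigonometric polynomials. Pushing forward by $z\mapsto z^q$ and using \eqref{eq:P}, we see that it is preserved by
\[ \mathcal LG(z)=q^{-2}\sum_{\eta^q=z}N(\eta)G(\eta)N(\eta)^*,\qquad\text{with}\quad g_{\mathcal LG}(z)=q^{-1}\sum_{\eta^q=z}g_G(\eta). \]
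Let $\Phi$ be a white vector at $0$, rescaled along with $u$. Take a Schwartz function $\phi\ge0$ with integral $1$ and with $\hat\phi$ supported in $(-1,1)$. By Poisson summation, $G=\sum_{n\in\Z}(\phi\Phi\Phi^*)(\omega+n)$ is a positive semidefinite trigonometric polynomial, and $\tr(G\Sigma)=dm$. The lower right block of $B^{-1}G(B^*)^{-1}$ is therefore a positive semidefinite $G_0\in\mathcal G$ with $g_{G_0}=1$.

If $d=2$, then $\tilde H=1/G_0$ is rational, and \eqref{eq:P} contradicts Lemma \ref{lem:scalar}. From now on $d=3$. Put $G_1=G_0+\mathcal LG_0$, so that $g_{G_1}=2$.

\emph{Step 2: $G_1$ is positive definite outside a finite set.} Otherwise $\det G_1\equiv0$. Then $G_0=\gamma xx^*$, where $\gamma$ is rational, $x\in\RR^2$, and $yx=1$ for some row $y$ over $\RR$. Since $N(z)G_0(z)N(z)^*\le q^2G_1(z^q)$, and the range of $G_1$ is generically $\C x$, we get $N(z)x(z)=r(z)x(z^q)$. Here $r_n(z)=y(z^{q^n})N_n(z)x(z)$ lies in $\RR$ and has bounded coefficients. So $h=x^*\tilde Hx=1/\gamma$ contradicts Lemma \ref{lem:scalar}. This proves the claim, and it follows that $\Sigma$ has only finitely many atoms.

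\emph{Step 3: \eqref{eq:P} has a rational, positive semidefinite solution $P\ne0$.} If $\det N\equiv0$, then by \eqref{eq:P}, $\tilde H$ is a scalar function times a rational matrix of rank one. The scalar is rational because $\tr(G_1\tilde H)=2$, and we take $P=\tilde H$.

Suppose that $\det N\not\equiv0$. Let $\mathcal D(z)$ be the affine space of Hermitian $2\times2$ matrices $P$ with $\tr(G(z)P)=g_G(z)$ for all $G\in\mathcal G$. Choose a maximal family in $\mathcal G$ that is independent over the real trigonometric polynomials. Since $g_G=\tr(G\tilde H)$ a.e., Cramer's rule shows that this family defines $\mathcal D(z)$ wherever its values are independent. So $\mathcal D(z)$ has constant dimension outside a finite set, and contains $\tilde H(z)$ for a.e.\ $z$.

The map $P\mapsto q^{-1}N(z)^*PN(z)$ sends $\mathcal D(z^q)$ into $\mathcal D(z)$. To see this, test $P$ against $\mathcal L(fG)$, where $f$ is a real trigonometric polynomial equal to $1$ at $z$ and to $0$ at the other $q$-th roots of $z^q$. Outside a finite set this map is injective, hence bijective, and it multiplies all determinants by the same positive number. On the hyperplane $\tr(G_1(z)P)=2$ the determinant is a strictly concave quadratic function, as one sees by reducing to $G_1(z)=I$. So it has a unique maximizer $P(z)$ in $\mathcal D(z)$. This maximizer is rational in $z$ and solves \eqref{eq:P}. It is positive semidefinite, because $\det P\ge\det\tilde H\ge0$ a.e.\ and $\tr(G_1P)=2$.

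\emph{Step 4: $\det P\not\equiv0$, and $N$ is invertible on the whole circle.} If $\det P\equiv0$, write $P=hy^*y$, where $h$ is rational, $y$ is a row over $\RR$, and $yx=1$ for some $x\in\RR^2$. Then \eqref{eq:P} gives $y(z^q)N(z)=r(z)y(z)$ and $qh(z)=|r(z)|^2h(z^q)$. Again $r_n(z)=y(z^{q^n})N_n(z)x(z)$, contrary to Lemma \ref{lem:scalar}. Thus $\det P\not\equiv0$, and
\begin{equation}\label{eq:det}
q^2\det P(z)=|\det N(z)|^2\det P(z^q).
\end{equation}

If $P$ has a pole at a point $z$ of the circle, it also has one at $z^q$. So it has one at a point $z_1$ with $z_1^{q^n}=z_1$ for some $n\ge1$. By positivity the order is even, say $P(z_1e(t))\sim P_0t^{-2j}$ with $j\ge1$ and $P_0\ne0$. Then \eqref{eq:P} gives $N_n(z_1)^*P_0N_n(z_1)=q^{n(1+2j)}P_0$. So $N_n(z_1)$ has spectral radius at least $q^{3n/2}$. But by \eqref{eq:block} its eigenvalues are eigenvalues of $\M_n(z_1)$, which have modulus at most $q^n$. Hence $P$ has no poles on the circle. By \eqref{eq:det}, a zero of $\det P$ on the circle would now give zeros at all its iterated preimages, of which there are infinitely many. So neither $\det P$ nor $\det N$ vanishes on the circle.

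\emph{Step 5: the contradiction.} By \eqref{eq:P} and Step 4, an atom of $\Sigma$ at a point $z\ne1$ would give atoms at all its iterated preimages. By Step 2, $\Sigma$ therefore has no atom except at $1$. By ergodicity and \eqref{eq:plancherel}, $\Sigma(\{1\})$ is a positive multiple of $\rho\rho^t$. So \eqref{eq:renorm} gives $\rho^t\M(z)=0$ whenever $z^q=1$ and $z\ne1$, while $\rho^t\M(1)=q\rho^t$. Thus the coefficients of $(\rho^t\M)_b$ in any residue class modulo $q$ add up to $\rho_b>0$. In other words, for every letter $b$ and every residue modulo $q$, some $\zeta(a)$ contains a tile of type $b$ whose left endpoint has that residue.

Cut each tile $a$ into unit cells $(a,i)$, $0\le i<u_a$. Then $\zeta(a)$ consists of $qu_a$ cells, which we divide into consecutive words $\zeta'(a,0),\dots,\zeta'(a,u_a-1)$ of length $q$. Put $\M'(z)=\sum_{j=0}^{q-1}z^jF_j$, where $(F_j)_{\alpha\beta}$ is $1$ if $\zeta'(\alpha)$ has the cell $\beta$ in position $j$, and $0$ otherwise. Each row of $F_j$ contains a single $1$, and we have just shown that no column is zero. So the $F_j$ are permutation matrices, and $\det\M'$ has extreme coefficients $\pm1$.

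Let $J(z)$ be the matrix with entries $J_{a,(a,i)}=z^i$ and zeros elsewhere. Then $J(z^q)\M'(z)=\M(z)J(z)$, since both sides record the positions of the cells in $\zeta(a)$. Adding the coordinate rows indexed by $(a,i)$, $i\ge1$, completes $J$ to a matrix $\hat J$ invertible over $\Z[z]$. The first $d$ rows of $\hat J(z^q)\M'(z)\hat J(z)^{-1}$ are $(\M(z),0)$. Hence $\det\M$ divides $\det\M'$ in $\Z[z]$, and has extreme coefficients $\pm1$. Since $\det B$ is a monomial, \eqref{eq:block} shows that the same is true of $\det N$. But by \eqref{eq:extreme} and \eqref{eq:det}, their product has modulus $q^2$.
\end{proof}

\section{Examples}\label{sec:examples}
\begin{example}
The $\Z$-actions of the families
\[ 0\mapsto0^n12,\quad1\mapsto1^{2n}02,\quad2\mapsto0122\qquad(n\ge3), \]
\[ 0\mapsto(01)^n2,\quad1\mapsto2(10)^n,\quad2\mapsto1^{2n+2}\qquad(n\ge1) \]
are shown to be singular in \cite{Y} for $n\ge20$ and $n\ge8$, respectively. In both families $\theta$ is a quadratic irrational and the remaining factor of the characteristic polynomial is linear. So Corollary \ref{cor:irreducible} gives singularity for all values of $n$ and all tile lengths.
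\end{example}

\begin{example}
Take $4n$ letters $a_i,b_i,\bar a_i,\bar b_i$, $i\in\Z/n\Z$. Define a substitution commuting with the involution $x\mapsto\bar x$ by
\[ a_i\mapsto a_ib_{i+1},\qquad b_i\mapsto a_i\bar b_{i+1}. \]
Its graph is strongly connected and has a loop, so it is primitive. Call a vector even or odd according to its parity under the involution. If $\xi$ is even and $w$ is odd, then $\M(\xi)w$ is odd, with entries $w_{a_i}\pm e(-\xi_{a_i})w_{b_{i+1}}$ at $a_i$ and $b_i$. Hence $\|\M(\xi)w\|=\sqrt2\,\|w\|$. For $\xi=0$ this gives a function of mean zero with unbounded Birkhoff sums, so the substitution is aperiodic. For every even $v>0$ the subspace $V$ consists of even vectors, and Theorem \ref{thm:criterion} gives a Lebesgue component. On even vectors $A$ has the eigenvalues $1+e(j/n)$, so this happens with $\dim V$ arbitrarily large.

For $n=1$ we get the Rudin--Shapiro substitution. Here $A^2$ has eigenvalues $4$ and $0$ on even vectors, and acts as $2I$ on odd ones. If $v_a-v_{\bar a}$ and $v_b-v_{\bar b}$ are rationally independent, then $V$ contains all the odd vectors. By Theorem \ref{thm:eigenvalue}, the $\R$-action with these tile lengths has purely singular spectrum.
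\end{example}

\begin{thebibliography}{99}
\bibitem{BFGR} M. Baake, N. P. Frank, U. Grimm and E. A. Robinson, Jr., Geometric properties of a binary non-Pisot inflation and absence of absolutely continuous diffraction, \emph{Studia Math.} 247 (2019), 109--154.
\bibitem{BGM} M. Baake, F. G\"ahler and N. Ma\~nibo, Renormalisation of pair correlation measures for primitive inflation rules and absence of absolutely continuous diffraction, \emph{Comm. Math. Phys.} 370 (2019), 591--635.
\bibitem{Ba} A. Bartlett, Spectral theory of $\Z^d$ substitutions, \emph{Ergodic Theory Dynam. Systems} 38 (2018), 1289--1341.
\bibitem{BeS} A. Berlinkov and B. Solomyak, Singular substitutions of constant length, \emph{Ergodic Theory Dynam. Systems} 39 (2019), 2384--2402.
\bibitem{Bo} J. Bourgain, On the spectral type of Ornstein's class one transformations, \emph{Israel J. Math.} 84 (1993), 53--63.
\bibitem{BS1} A. I. Bufetov and B. Solomyak, A spectral cocycle for substitution systems and translation flows, \emph{J. Anal. Math.} 141 (2020), 165--205.
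\bibitem{BS2} A. I. Bufetov and B. Solomyak, On substitution automorphisms with pure singular spectrum, \emph{Math. Z.} 301 (2022), 1315--1331.
\bibitem{CS} A. Clark and L. Sadun, When size matters: subshifts and their related tiling spaces, \emph{Ergodic Theory Dynam. Systems} 23 (2003), 1043--1057.
\bibitem{DK} F. M. Dekking and M. Keane, Mixing properties of substitutions, \emph{Z. Wahrsch. Verw. Gebiete} 42 (1978), 23--33.
\bibitem{EPSW} G. Everest, A. van der Poorten, I. Shparlinski and T. Ward, \emph{Recurrence Sequences}, Amer. Math. Soc., 2003.
\bibitem{F} N. P. Frank, Substitution sequences in $\Z^d$ with a non-simple Lebesgue component in the spectrum, \emph{Ergodic Theory Dynam. Systems} 23 (2003), 519--532.
\bibitem{KLS} S. Klassert, D. Lenz and P. Stollmann, Discontinuities of the integrated density of states for random operators on Delone sets, \emph{Comm. Math. Phys.} 241 (2003), 235--243.
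\bibitem{M} B. Moss\'e, Reconnaissabilit\'e des substitutions et complexit\'e des suites automatiques, \emph{Bull. Soc. Math. France} 124 (1996), 329--346.
\bibitem{N} K. Nishioka, \emph{Mahler Functions and Transcendence}, Lecture Notes in Math. 1631, Springer, 1996.
\bibitem{Q} M. Queff\'elec, \emph{Substitution Dynamical Systems -- Spectral Analysis}, 2nd ed., Lecture Notes in Math. 1294, Springer, 2010.
\bibitem{RS} H. Rajabzadeh and P. Safaee, Twisted cocycle for interval exchange transformations: invariant structures and Lyapunov spectrum, arXiv:2501.16824.
\bibitem{S} B. Solomyak, On the Lyapunov spectrum of the twisted cocycle for substitutions, arXiv:2502.14308.
\bibitem{Y} R. Yaari, Uniformly distributed orbits in $\T^d$ and singular substitution dynamical systems, arXiv:2108.13882.
\end{thebibliography}

\end{document}
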